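\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{natbib}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\Var}{\mathrm{Var}}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\newtheorem{corr}{Corollary}

\begin{document}

\title{Exact computational limits for single-index models\\ with adversarial outliers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study estimation of the direction in a $p$-dimensional single-index model when an adversary replaces a fraction $\eps$ of the observations, covariables included. For every link, every $\eps\in(0,1)$ and every integer $m\ge1$, we define a number $\rho_m(\eps)$ through a univariate moment problem. Outside a countable set of values of $\eps$, it is the exact limit of efficient estimation, in the following sense. From $n\gg p^m\log p$ observations, a polynomial-time procedure returns a list of bounded size whose best correlation with the true direction is at least $\rho_m(\eps)$, up to any fixed error. No efficient statistical query algorithm does better at an effective sample size $p^{m+1-a}$, $a>0$. Hence moment matching, the standard source of lower bounds in robust estimation, is the only obstruction in these models. With nearly linear sample size, the critical fraction of outliers is about $0.2615$ for noiseless linear regression and $0.117$ for noiseless phase retrieval.
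\end{abstract}

\section{Introduction}

In a single-index model, the response depends on a $p$-dimensional covariable only through its projection on an unknown direction. For Gaussian design and clean data, the cost of finding this direction is well understood. Least squares works whenever the response is correlated with the index \citep{bril82}, and spectral methods cover links such as phase retrieval \citep{momo19}. In general, efficient methods need about $p^{\max(1,k^*/2)}$ observations. Here $k^*$, the generative exponent, is the order of the first conditional moment of the index, given the response, which is not Gaussian \citep{dplb24}.

Much less is known when some observations are arbitrary. Polynomial-time estimators are available for particular links and a sufficiently small fraction of outliers, for example in linear regression \citep{dks19,adil26}, generalized linear models \citep{adks22} and phase retrieval \citep{bure25}. General links have been treated when only the responses are corrupted \citep{dikr25}. Lower bounds mostly follow the method of \citet{dks17}: the outliers are placed so that the first few moments along the hidden direction become Gaussian, and this defeats statistical query algorithms. It has been applied to regression by \citet{dks19}, \citet{dkpps21} and \citet{adil26}. Upper and lower bounds are derived separately for each model, and at best they agree up to constant factors. This leaves a basic question open. If the adversary \emph{cannot} match the moments, can the direction always be found efficiently, at the sample size which these moments suggest?

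We show that the answer is yes, for every link, every number of moments and every fraction of outliers. There is no loss of a constant in the fraction of outliers or in the accuracy. As a consequence, we obtain the optimal accuracy at every polynomial sample size as the solution of a low-dimensional variational problem. To our knowledge such an exact result is new even for linear regression. The same theorems cover non-Gaussian component analysis, where there is no response.

The main difficulty is on the algorithmic side. Filtering methods \citep{dkklms16,dks18} discard clean observations in proportion to the outliers they remove, which rules out an exact threshold. We filter with sums of squares whose Gaussian variance is heavily penalized. These are almost constant on the clean data, so that they remove almost none of it. When no such polynomial detects outliers any more, the optimality condition of the penalized problem forces its solution to depend on the hidden direction.

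Several ingredients are taken from earlier work. Deducing correlation from the optimality condition of a convex program with a quadratic penalty is close to an argument of \citet{host17}. Directions already found are treated as additional responses, as in \citet{dikr25}. New ones are read off from an outer product of gradients, as in \citet{hjps01}. Duality between moment matching and polynomial certificates was used for agnostic learning by \citet{dkpz21}. Our statistical query bound follows the moment method of \citet{dkrs23}.

\section{The model and a penalized filtering procedure}\label{sec.method}

Let $P$ be any probability distribution on $\R^2$ and let $v\in\R^p$ be an unknown unit vector. The clean data are $n$ independent copies of $(X,Y)$, where
\begin{equation}\label{model}
X=Zv+(I-vv^T)\bG,\qquad (Z,Y)\sim P,\qquad \bG\sim{\cal N}(0,I_p)\ \mbox{independent of}\ (Z,Y).
\end{equation}
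If $Z\sim{\cal N}(0,1)$, this is the single-index model with standard Gaussian design and an arbitrary conditional distribution of $Y$ given $v^TX$. A known design covariance can be removed by a linear transformation. If $Y$ is constant, \eqref{model} is non-Gaussian component analysis.

An adversary who knows $v$ and sees the clean data replaces at most $\eps n$ of the pairs by arbitrary values. We observe the result, denoted by $(X_i,Y_i)$, $i=1,\ldots,n$. Throughout, $P$, $\eps\in(0,1)$ and an integer $m\ge1$ are fixed, and $p\to\infty$.

The adversary can plant competing directions. Following \citet{csv17}, we therefore let an estimator return a list ${\cal U}$ of unit vectors, of a size not depending on $n$ or $p$. Its accuracy is the \emph{overlap} $\max_{u\in{\cal U}}u^Tv$.

The procedure uses constants $M>1$, $\lambda\ge1$ and $\eta,\xi,c,\delta\in(0,1]$, and a partition of $\R^2$ into cells $C_1,\ldots,C_K$. They are specified in Section \ref{subsec.tuning}. The basic step takes a unit vector $u$ and searches for further directions. Let $b(i)$ be the index of the cell containing $(Y_i,u^TX_i)$. Let ${\cal S}_u$ be the set of tuples $s=(s_1,\ldots,s_K)$ in which each $s_b$ is a sum of squares of polynomials of degree at most $m$ in $(I-uu^T)x$, with $\EE s_b(\bG)=1$. For tuples of functions we use the inner product $\langle s,s'\rangle=\sum_b\EE[s_b(\bG)s'_b(\bG)]$, so that $\|s-1\|^2=\sum_b\Var(s_b(\bG))$. Given weights $\omega_i\in[0,1]$, put
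\[
S_i(s)=\min\{s_{b(i)}(X_i),M\}-1,\qquad F_\omega(s)=\frac1n\sum_{i=1}^n\omega_iS_i(s).
\]
Starting from $\omega_i=1$ for all $i$, the basic step runs as follows.
\begin{enumerate}
\item Compute $\hat s\in{\cal S}_u$ which maximizes, up to an additive error $\xi$,
\begin{equation}\label{program}
F_\omega(s)-\lambda\|s-1\|^2 .
\end{equation}
\item If $F_\omega(\hat s)\ge\eta$, multiply each $\omega_i$ by $1-S_i(\hat s)_+/M$ and return to 1.
\item Otherwise, return the span $U(u)$ of the eigenvectors of
\[
\Gamma=\sum_{b=1}^K\EE[\nabla\hat s_b(\bG)\nabla\hat s_b(\bG)^T]
\]
whose eigenvalues are at least $c$.
\end{enumerate}
The full procedure starts from ${\cal U}=\{e_1,-e_1\}$ and performs $\lceil1/\delta\rceil$ rounds. In each round, for every $u$ in the current list, it adds a $\delta$-net of the unit sphere of $\mathrm{span}(u)+U(u)$.

In a basis of orthonormal Hermite polynomials, each $s_b$ is represented by a positive semidefinite matrix with trace one and order at most $(p+1)^m$. The criterion \eqref{program} is concave in these matrices, and it has to be maximized only to constant accuracy. The matrix $\Gamma$ is an explicit function of the coefficients of $\hat s$. Each of the three operations thus takes time polynomial in the size of the data.

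\section{The optimal overlap}\label{sec.main}

Write $G$ for a standard normal variable. Consider distributions of a pair $(Z,L)$ in $\R\times\R^2$, and let ${\cal M}_m$ be the set of those satisfying
\[
\EE[Z^j\mid L]=\EE G^j\quad\mbox{almost surely},\qquad j=1,\ldots,2m .
\]
The marginal distribution of $L$ is unrestricted. For a distribution $R$ on $\R\times\R^2$, define the total variation distance
\[
\Delta_m(R)=\inf_{Q\in{\cal M}_m}\TV(R,Q).
\]
This is the fraction of outliers needed to hide $Z$ from moments of order at most $2m$.

Suppose that a unit vector $u$ with $u^Tv=\rho\in[0,1)$ is known. What remains to be found is $w=(v-\rho u)/\sqrt{1-\rho^2}$, and $u^TX$ can serve as a second response. The distribution of $(w^TX,(Y,u^TX))$ under \eqref{model} depends only on $\rho$. It is
\begin{equation}\label{Prho}
P_\rho=\mbox{the law of}\ \Big(\sqrt{1-\rho^2}\,Z-\rho G,\ \big(Y,\ \rho Z+\sqrt{1-\rho^2}\,G\big)\Big),
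\end{equation}
with $G$ independent of $(Z,Y)\sim P$. We define
\[
\rho_m(\eps)=\inf\{\rho\in[0,1):\ \Delta_m(P_\rho)<\eps\},\qquad\inf\emptyset=1 .
\]

\subsection{What can be attained}

Fix $\rho_0\in[0,1)$.

\medskip\noindent\textbf{Assumptions.}
\begin{description}
\item[(A1)] $\Delta_m(P_\rho)>\eps$ for all $\rho\in[0,\rho_0]$.
\item[(A2)] $n/(p^m\log p)\to\infty$.
\end{description}
No smoothness or moment condition is imposed on $P$.

\begin{theo}\label{th1}
Under (A1) and (A2), there are tuning constants, depending only on $(P,m,\eps,\rho_0)$, with the following property. The procedure of Section \ref{sec.method} runs in polynomial time, returns a list ${\cal U}$ of bounded size, and satisfies
\[
\PP\Big[\max_{u\in{\cal U}}u^Tv>\rho_0\Big]\to1,
\]
uniformly over $v$ and over all adversaries.
\end{theo}
Section \ref{sec.proofs} contains the proofs of this and all later statements.

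\subsection{What cannot be attained}

A statistical query (SQ) algorithm \citep{kearns98} accesses the distribution of the data by choosing, adaptively, measurable functions $f$ with values in $[-1,1]$. For each of them it receives $\EE f(X,Y)$ up to an error $\tau$, the tolerance. Tolerance $\tau$ corresponds to an effective sample size $\tau^{-2}$.

\begin{theo}\label{th2}
Suppose that $\Delta_m(P_\rho)<\eps'<\eps$ for some $\rho\in[0,1)$. Let $a\in(0,1)$ and $\gamma=a/(2m+2)$. Consider a possibly randomized SQ algorithm which makes at most $2^{p^\gamma}$ queries of tolerance $p^{-(m+1-a)/2}$ and returns a list ${\cal U}$ of at most $2^{p^\gamma}$ unit vectors. Then there are a direction $v$, a distribution within total variation distance $\eps'$ of \eqref{model}, and valid answers for this distribution, such that
\[
\PP\Big[\max_{u\in{\cal U}}u^Tv>\rho+a\Big]\to0 .
\]
\end{theo}
Since $\eps'<\eps$, our adversary can produce an i.i.d.\ sample from this distribution by coupling, with probability tending to one.

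\begin{corr}\label{corr1}
Let $\eps$ be a continuity point of the non-increasing function $\rho_m$. Every overlap smaller than $\rho_m(\eps)$ is attained in polynomial time when $n\gg p^m\log p$. No overlap larger than $\rho_m(\eps)$ is attained with polynomially many statistical queries at effective sample size $p^{m+1-a}$, for any $a>0$.
\end{corr}

\noindent\textbf{Remark 1.} The number $\eps_m=\Delta_m(P_0)$ is the critical fraction of outliers for obtaining any non-vanishing overlap. For $\eps>\eps_m$, Theorem \ref{th2} applies with $\rho=0$. For $\eps<\eps_m$, assumption (A1) holds with some $\rho_0>0$, because condition \eqref{cert} below is stable under small changes of $\rho$.

\section{Computing the thresholds}\label{sec.compute}

Let $h_k$ be the orthonormal Hermite polynomials and $h=(h_0,\ldots,h_m)^T$. Let $(Z,L)\sim R$. A measurable function $g:\R\times\R^2\to[0,1]$ describes the probability with which the adversary keeps an observation. Put
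\[
H_g(L)=\EE[g(Z,L)h(Z)h(Z)^T\mid L],\qquad\Lambda(g)=\EE\,\lambda_{\max}(H_g(L))\in[0,\infty].
\]
Let ${\cal A}$ be the set of positive semidefinite matrices of order $m+1$ with trace one. For $A:\R^2\to{\cal A}$ write
\[
\varphi_A(z,\ell)=h(z)^TA(\ell)h(z).
\]
For each $\ell$ this is a sum of squares in $z$ with $\EE\varphi_A(G,\ell)=1$.

\begin{prop}\label{prop1}
For every distribution $R$ on $\R\times\R^2$:
\begin{enumerate}
\item $\Delta_m(R)=\inf\{1-\EE g:\ \Lambda(g)\le1\}$.
\item If $\Delta_m(R)<\eps$, there is a $Q$ with $\TV(R,Q)<\eps$ under which $Z$ is bounded and $\EE[Z^j\mid L]=\EE G^j$ for all $j\le2m+1$.
\item $\Delta_m(R)>\eps$ if and only if there are a continuous $A:\R^2\to{\cal A}$ and a number $M>1$ with
\begin{equation}\label{cert}
\EE_R\min\{\varphi_A(Z,L),M\}>1+\eps M .
\end{equation}
\end{enumerate}
\end{prop}
By statement 2, one further odd moment can be matched at no cost. This is why only integer powers of $p$ occur in Corollary \ref{corr1}.

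\begin{prop}\label{prop2}
Let $Z\sim{\cal N}(0,1)$.
\begin{enumerate}
\item (Linear regression.) If $Y=Z$, then for all $\rho\in[0,1)$,
\[
\Delta_m(P_\rho)=\eps_m=1-\sup\big\{\EE g(G):\ 0\le g\le1,\ \EE[g(G)|h(G)|^2]\le1\big\}.
\]
\item (Phase retrieval.) If $Y=|Z|$, then $\eps_1=\PP[|G|>t]$, where $\EE[\max(1,G^2)\,I(|G|\le t)]=1$.
\item (General link.) Let $k^*$ be the smallest $k\ge1$ for which $\EE[h_k(Z)\mid Y]$ does not vanish almost surely. Then $\eps_m>0$ if and only if $k^*\le2m$.
\end{enumerate}
\end{prop}

In statement 1 we have $|h(z)|^2=1+z^2$ for $m=1$ and $|h(z)|^2=(3+z^4)/2$ for $m=2$. Both increase with $|z|$, so the optimal $g$ is the indicator of an interval $[-t,t]$, and $\eps_m=\PP[|G|>t]$. Table \ref{tab1} gives the rounded solutions.

\begin{table}[!htb]
\begin{center}
\begin{tabular}{l|c|l|c|c}
model & $m$ & equation for $t$ & $t$ & $\eps_m$\\ \hline
$Y=Z$ & 1 & $\EE[(1+G^2)\,I(|G|\le t)]=1$ & 1.123 & 0.2615\\
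$Y=Z$ & 2 & $\EE[(3+G^4)\,I(|G|\le t)]=2$ & 0.917 & 0.359\\
$Y=|Z|$ & 1 & $\EE[\max(1,G^2)\,I(|G|\le t)]=1$ & 1.566 & 0.117
\end{tabular}
\end{center}
\caption{Critical fractions of outliers for sample sizes between $p^m\log p$ and $p^{m+1-a}$.}\label{tab1}
\end{table}

\noindent\textbf{Remark 2.} For $Y=Z$, the optimal overlap drops from one to zero at $\eps_m$. If $\eps<\min(\eps_m,1/2)$, no list is needed in this model. The empirical quantiles of $|w^TX|$ converge uniformly over unit vectors $w$. Hence the median of the observed $|Y_i-u^TX_i|$ lies between two positive constants times $|u-v|$, for all $u$. The element of ${\cal U}$ with the smallest median is therefore as accurate as the best one, up to a constant factor. Minimizing this median over all of $\R^p$ tolerates every $\eps<1/2$ with $n\gg p$ \citep{rous84}. For efficient SQ algorithms at subquadratic sample size, the limit is $0.2615$.

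\section{Discussion}

Theorems \ref{th1} and \ref{th2} reduce a computational question in dimension $p$ to a moment problem on the line. Outside boundary cases, either the adversary can make $2m$ conditional moments Gaussian, and then the remaining direction stays hidden up to sample size $p^{m+1-a}$. Or there is a certificate \eqref{cert}, and then $n\gg p^m\log p$ observations suffice to make progress. The procedure does not need the certificate itself, and it depends on the link only through its tuning constants.

The results have limitations. The lower bound concerns SQ algorithms and not all polynomial-time algorithms; on some noiseless problems without outliers, lattice methods are known to beat SQ bounds \citep{zswb22}. The constants in Theorem \ref{th1}, including the length of the list, can be very large near the threshold. Finally, Lemma \ref{lemm1} uses that the index is one-dimensional. With several indices, a positive definite moment matrix need not come from a measure, and we make no claim for that case.

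\section{Proofs}\label{sec.proofs}

\subsection{Proof of Proposition \ref{prop1}}

Expectations are under $R$ unless indicated otherwise. We first note that
\begin{equation}\label{Lambda}
\Lambda(g)=\sup_A\EE[g\varphi_A],
\end{equation}
whether the supremum is over measurable or over continuous $A:\R^2\to{\cal A}$. If $g$ vanishes for $|z|>B$, then $H_g$ is bounded and $\EE[g\varphi_A]=\EE\,\mathrm{tr}(A(L)H_g(L))$. This is maximized by the normalized projection on the top eigenspace of $H_g(L)$. The maximizer can be approximated in $L_1$ by continuous functions, which we then project on the convex set ${\cal A}$. General $g$ are handled by monotone convergence as $B\to\infty$.

\begin{lemm}\label{lemm1}
Suppose that $g$ vanishes for $|z|>B$ and that $\Lambda(g)<1$. Then there is a distribution $Q$ with $\TV(R,Q)\le1-\EE g$ under which $Z$ is bounded and $\EE_Q[Z^j\mid L]=\EE G^j$ for all $j\le2m+1$.
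\end{lemm}
\begin{proof}
Put $\theta=1-\Lambda(g)$ and $r(\ell)=\lambda_{\max}(H_g(\ell))+\theta$. Then $r$ is bounded and $\EE r(L)=1$. Define
\[
\mu_j(\ell)=r(\ell)\,\EE G^j-\EE[gZ^j\mid L=\ell],\qquad j=0,\ldots,2m+1 .
\]
These numbers are bounded uniformly in $\ell$. In the Hermite basis, the Hankel matrix $(\mu_{i+j})_{i,j=0}^m$ becomes $r(\ell)I-H_g(\ell)\succeq\theta I$. Its smallest eigenvalue is therefore bounded away from zero.

We now use Gauss quadrature, see for example \citet{cufi91}. If $(\mu_{i+j})_{i,j=0}^m$ is positive definite, there is a unique positive measure with $m+1$ atoms and moments $\mu_0,\ldots,\mu_{2m+1}$. It depends continuously on the moments, and its atoms are the eigenvalues of $(\mu_{i+j})^{-1}(\mu_{i+j+1})$. Denote this measure by $\nu_\ell$. By the preceding bounds, its atoms are bounded uniformly in $\ell$. With $R_L$ the marginal distribution of $L$, set
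\[
Q(dz,d\ell)=g(z,\ell)R(dz,d\ell)+\nu_\ell(dz)R_L(d\ell).
\]
The marginal of $L$ under $Q$ is $r\,dR_L$, so $Q$ is a probability measure, and its conditional moments are the required ones. Both $Q$ and $R$ dominate $g\,dR$, which gives the bound on their distance.
\end{proof}

\noindent\emph{Statements 1 and 2.} Let $Q\in{\cal M}_m$ and let $g$ be the density of $\min(R,Q)$ with respect to $R$. Then $1-\EE g=\TV(R,Q)$. Also $\EE[g\varphi_A]\le\EE_Q\varphi_A=1$ for all $A$, so that $\Lambda(g)\le1$. Conversely, if $\Lambda(g)\le1$, we apply Lemma \ref{lemm1} to $(1-1/B)\,g\,I(|z|\le B)$ with $B$ large. This yields a distribution with the properties in statement 2 whose distance from $R$ exceeds $1-\EE g$ by arbitrarily little. Both statements follow.

\medskip\noindent\emph{Statement 3.} Every $Q\in{\cal M}_m$ satisfies $\EE_Q\min(\varphi_A,M)\le1$. Hence $M\Delta_m(R)\ge\EE\min(\varphi_A,M)-1$, and \eqref{cert} implies $\Delta_m(R)>\eps$.

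Conversely, let $\eps<\eps'<\Delta_m(R)$ and $\theta=(1-\eps)/(1-\eps')>1$. The set ${\cal G}=\{g:0\le g\le1,\ \EE g\ge1-\eps\}$ is convex and weakly compact in $L_2(R)$. Every $g\in{\cal G}$ has $\Lambda(g)>\theta$, since otherwise statement 1, applied to $g/\theta$, would give $\Delta_m(R)\le\eps'$. Let $\Psi$ be the convex set of bounded measurable $\psi$ such that $0\le\psi\le\varphi_A$ for some continuous $A$. By \eqref{Lambda} and the minimax theorem \citep{sion58},
\[
\sup_{\psi\in\Psi}\min_{g\in{\cal G}}\EE[g\psi]=\min_{g\in{\cal G}}\Lambda(g)\ge\theta>1 .
\]
Choose $\psi\le\varphi_A$ for which the inner minimum exceeds one. Choose $M$ with $\PP[\psi>M]\le\eps\le\PP[\psi\ge M]$. There is a $g$ with $\EE g=1-\eps$ which equals one on $\{\psi<M\}$ and zero on $\{\psi>M\}$. For this $g$,
\[
1<\EE[g\psi]=\EE\min(\psi,M)-\eps M\le\EE\min(\varphi_A,M)-\eps M .
\]
This is \eqref{cert}, and it forces $M>1$.\hfill$\Box$

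\subsection{Proof of Theorem \ref{th1}}

We denote the clean observations by $(X_i^0,Y_i^0)$ and put $Z_i=v^TX_i^0$. For a single function $f$, we write $\|f\|^2=\EE f(\bG)^2$.

\subsubsection{A uniform bound on the clean data}

Let ${\cal S}$ be the set of sums of squares $s$ of polynomials of degree at most $m$ on $\R^p$, with $\EE s(\bG)=1$. Gaussian hypercontractivity gives $\|q^2\|\le3^m\|q\|^2$ for $q$ of degree at most $m$. Therefore
\begin{equation}\label{hyper}
\|s-1\|\le\|s\|\le3^m\qquad(s\in{\cal S}).
\end{equation}
For $B>0$ define $C_B^2=\max_{|z|\le B}\sum_{k=0}^{2m}h_k(z)^2$.

\begin{lemm}\label{lemm2}
Under (A2), for each fixed $B$,
\[
\sup_{s\in{\cal S}}\Big\{\frac1n\sum_{i=1}^nI(|Z_i|\le B)\,|s(X_i^0)-1|-C_B\|s-1\|\Big\}\le o_P(1).
\]
\end{lemm}
\begin{proof}
A polynomial $f$ of degree at most $2m$ can be written as $\sum_{k\le2m}h_k(v^Tx)f_k(x)$, where $f_k$ depends only on $(I-vv^T)x$ and $\sum_k\|f_k\|^2=\|f\|^2$. By the Cauchy--Schwarz inequality, under \eqref{model},
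\begin{equation}\label{transfer}
\EE[I(|Z|\le B)f(X)^2]\le C_B^2\|f\|^2 .
\end{equation}
So the expectation of the average in the lemma is at most $C_B\|s-1\|$, and it remains to bound the deviation from the expectation.

Let $\mathbf h(x)$ be the vector of orthonormal Hermite polynomials of degree at most $m$ on $\R^p$. The elements of ${\cal S}$ are the functions $\mathbf h^TA\mathbf h$ with $A\succeq0$ and $\mathrm{tr}A=1$. Let $\sigma_i$ be independent random signs and
\[
W_i=\sigma_iI(|Z_i|\le B)\,\mathbf h(X_i^0)\mathbf h(X_i^0)^T .
\]
By symmetrization and contraction \citep{leta91}, the expected supremum of the deviation is at most $4n^{-1}\EE\|\sum_iW_i\|_{\rm op}+4n^{-1/2}$. For independent centered symmetric matrices of order at most $(p+1)^m$, Theorem I of \citet{tropp16} gives
\[
\EE\Big\|\sum_iW_i\Big\|_{\rm op}\le C\sqrt{\log p}\,\Big\|\sum_i\EE W_i^2\Big\|_{\rm op}^{1/2}+C\log p\,\Big(\EE\max_i\|W_i\|_{\rm op}^2\Big)^{1/2}.
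\]
Here and in the rest of this proof, $C$ depends only on $m$ and $B$.

Since $h_k(z)^2\le C(1+z^2)^k$ for $k\le m$, we have $|\mathbf h(x)|^2\le C(p+|x|^2)^m$. On $\{|Z_i|\le B\}$, the quantity $|X_i^0|^2$ is at most $B^2$ plus a $\chi^2_{p-1}$ variable. Hence $\EE\max_i\|W_i\|_{\rm op}^2\le C(p+\log n)^{2m}$. For a unit vector $\alpha$, the Cauchy--Schwarz inequality, \eqref{transfer} and \eqref{hyper} yield
\[
\alpha^T\EE W_i^2\,\alpha\le\big(\EE[I(|Z|\le B)|\mathbf h(X)|^4]\big)^{1/2}\,C_B\|(\alpha^T\mathbf h)^2\|\le Cp^m .
\]
The expected supremum is thus at most $C\sqrt{p^m\log p/n}+C(p+\log n)^m\log p/n$, which tends to zero by (A2).
\end{proof}

\subsubsection{Choice of the constants}\label{subsec.tuning}

By (A1) and Proposition \ref{prop1}, each $P_\rho$ with $\rho\le\rho_0$ has a certificate \eqref{cert}. For a fixed certificate, the left side of \eqref{cert} is continuous in $\rho$, by \eqref{Prho} and bounded convergence. By compactness there are finitely many pairs $(A_j,M_j)$ and an $\eta\in(0,1]$ such that, with $\psi_j=\min(\varphi_{A_j},M_j)$,
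\begin{equation}\label{margin}
\max_j\big\{\EE_{P_\rho}\psi_j-1-\eps M_j\big\}\ge6\eta\qquad\mbox{for all }\rho\in[0,\rho_0].
\end{equation}
Let $M=\max_jM_j$, and choose $B$ with $\PP[|Z|>B]\le\eta/(2M)$.

The family $\{P_\rho\}$ is tight. Choose a cube $[-r,r)^3$ whose complement has probability at most $\eta/(2M)$ under every $P_\rho$. Divide it by a regular grid into small cubes on which every $\psi_j$ varies by at most $\eta/2$. The cells $C_1,\ldots,C_K$ are the squares of the induced grid on $[-r,r)^2$, together with the complement of $[-r,r)^2$. Fix a point $\ell_b$ in each $C_b$. Finally, put $D=3^m\sqrt K$ and
\[
\lambda=\frac{4C_B^2KM^3}{\eta^4},\qquad\xi=\frac{\eta^2}{64\lambda D^2},\qquad c=\frac{\eta^2}{32\lambda^2D^2},\qquad\delta=\frac{(1-\rho_0^2)\,c}{8mD^2}.
\]
By \eqref{hyper}, $\|s-1\|\le D$ for all $s\in{\cal S}_u$.

Let ${\cal E}$ be the event on which the following three statements hold.
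\begin{description}
\item[(E1)] At most $\eta n/M$ indices satisfy $|Z_i|>B$.
\item[(E2)] The supremum in Lemma \ref{lemm2} is at most $\eta^2/(2MK)$.
\item[(E3)] For all unit vectors $u,w$, the empirical and the true probabilities of the small cubes under $(w^TX^0,Y^0,u^TX^0)$ have absolute differences summing to at most $\eta/M$.
\end{description}
The sets in (E3) are intersections of six half-spaces in $\R^{p+1}$. They form a class of Vapnik--Chervonenkis dimension $O(p)$, and $n/p\to\infty$. Hence $\PP[{\cal E}]\to1$. The event ${\cal E}$ involves only the clean data, and its probability does not depend on $v$. The remaining argument is deterministic and takes place on ${\cal E}$.

\subsubsection{Analysis of the basic step}

Each update in operation 2 lowers the average weight by at least $F_\omega(\hat s)/M\ge\eta/M$. So there are at most $M/\eta$ updates. Since $\hat s_b$ has degree at most $2m$,
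\begin{equation}\label{trace}
\mathrm{tr}\,\Gamma\le2m\|\hat s-1\|^2\le2mD^2,
\end{equation}
and $\dim U(u)\le2mD^2/c$. The nets can therefore be chosen of bounded size. This proves the claims about the running time and the size of the list.

\begin{lemm}\label{lemm3}
On ${\cal E}$, let $u$ be a unit vector with $\rho=u^Tv\in[0,\rho_0]$, and let $w=(v-\rho u)/\sqrt{1-\rho^2}$. Then $U(u)$ is orthogonal to $u$, and the projection of $w$ on $U(u)$ has squared length at least $c/(2mD^2)$.
\end{lemm}
\begin{proof}
Call an index $i$ good if the observation was not replaced and $|Z_i|\le B$.

\emph{Good observations lose little weight.} The criterion \eqref{program} vanishes at $s=1$, and $F_\omega\le M-1$. Since $\xi\le1$, every computed $\hat s$ satisfies $\lambda\|\hat s-1\|^2\le M$. By (E2),
\[
\frac1n\sum_{i\ {\rm good}}S_i(\hat s)_+\le\sum_{b=1}^K\frac1n\sum_{i\ {\rm good}}|\hat s_b(X_i^0)-1|\le C_B\sqrt{KM/\lambda}+\frac{\eta^2}{2M}=\frac{\eta^2}M .
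\]
One update thus removes a total weight of at most $n\eta^2/M^2$ from the good indices. Consequently, at all times,
\begin{equation}\label{loss}
\frac1n\sum_{i\ {\rm good}}(1-\omega_i)\le\frac\eta M .
\end{equation}

\emph{The certificate keeps a large score.} Let $j$ attain the maximum in \eqref{margin}, and define $s_b^*(x)=\varphi_{A_j}(w^Tx,\ell_b)$. As $w$ is orthogonal to $u$, we have $s^*\in{\cal S}_u$. Put $T_i=\psi_j(w^TX_i^0,\ell_b)-1$, where $C_b$ is the cell containing $(Y_i^0,u^TX_i^0)$. Then $-1\le T_i\le M_j-1$. If $(w^TX_i^0,Y_i^0,u^TX_i^0)$ lies in a small cube, then $T_i+1$ is at least the infimum of $\psi_j$ on that cube. The choice of the grid, (E3) and \eqref{margin} give
\[
\frac1n\sum_{i=1}^nT_i\ge\EE_{P_\rho}\psi_j-1-2\eta\ge\eps M_j+4\eta .
\]
For good $i$ we have $S_i(s^*)\ge T_i$, and so $\omega_iS_i(s^*)\ge T_i-M_j(1-\omega_i)$. For every other $i$ we have $\omega_iS_i(s^*)\ge-1\ge T_i-M_j$. By (E1) there are at most $(\eps+\eta/M)n$ such indices. Together with \eqref{loss}, this shows that at all times
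\begin{equation}\label{score}
F_\omega(s^*)\ge\eps M_j+4\eta-M_j(\eps+\eta/M)-M_j\eta/M\ge2\eta .
\end{equation}

\emph{The final solution is correlated with the certificate.} When operation 3 is reached, $F_\omega(\hat s)<\eta$. Compare $\hat s$ with $\hat s+t(s^*-\hat s)\in{\cal S}_u$, where $t=\eta/(16\lambda D^2)$. Near optimality of $\hat s$ and concavity of $F_\omega$ imply
\[
t\big(F_\omega(s^*)-F_\omega(\hat s)\big)-2\lambda t\langle\hat s-1,s^*-\hat s\rangle-\lambda t^2\|s^*-\hat s\|^2\le\xi=t\eta/4 .
\]
Using \eqref{score} and $\|s^*-\hat s\|\le2D$, we obtain $2\lambda\langle\hat s-1,s^*-\hat s\rangle\ge\eta/2$. Adding $2\lambda\|\hat s-1\|^2$ to the left side gives
\[
\langle\hat s-1,s^*-1\rangle\ge\frac\eta{4\lambda}.
\]

\emph{Extracting the direction.} Let $\bar s_b=\EE[\hat s_b(\bG)\mid w^T\bG]$. Since $s^*$ depends only on $w^Tx$, the last inner product is unchanged when $\hat s$ is replaced by $\bar s$. Hence $\|\bar s-1\|\ge\eta/(4\lambda D)$. By Jensen's inequality and the Gaussian Poincar\'e inequality,
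\[
w^T\Gamma w=\sum_b\EE\big(w^T\nabla\hat s_b(\bG)\big)^2\ge\|\bar s-1\|^2\ge2c .
\]
If $\Pi$ is the projection on $U(u)$, then also $w^T\Gamma w\le c+|\Pi w|^2\,\mathrm{tr}\,\Gamma$. The bound on $|\Pi w|^2$ now follows from \eqref{trace}. Finally, each $\hat s_b$ is constant along $u$, so $\Gamma u=0$ and $U(u)$ is orthogonal to $u$.
\end{proof}

\subsubsection{Completion of the proof}

The initial list has non-negative overlap. Suppose that, at the start of a round, the best element $u$ has $\rho=u^Tv\le\rho_0$. By Lemma \ref{lemm3}, the projection of $v$ on $\mathrm{span}(u)+U(u)$ has squared length at least
\[
\rho^2+\frac{(1-\rho_0^2)\,c}{2mD^2}=\rho^2+4\delta .
\]
This length and $\rho$ are both at most one, so the length is at least $\rho+2\delta$. The net then contains a vector $u'$ with $u'^Tv\ge\rho+\delta$. The overlap thus grows by $\delta$ in each round until it exceeds $\rho_0$, which happens within $\lceil1/\delta\rceil$ rounds.\hfill$\Box$

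\subsection{Proof of Theorem \ref{th2}}

By Proposition \ref{prop1}, there is a $Q$ with $\TV(P_\rho,Q)<\eps'$ under which $|Z|\le B$ for some $B$, and $\EE_Q[h_k(Z)\mid L]=0$ for $1\le k\le2m+1$. Put $d=p-1$. We write an observation as $(x,\ell)$, where $x\in\R^d$ consists of the last $d$ covariables, and $\ell$ consists of the response and the first covariable.

Let $w$ be uniform on the unit sphere of $\R^d$ and $v=(\rho,\sqrt{1-\rho^2}\,w)$. Let $Q_w$ be the law of $(Zw+(I-ww^T)\bG,L)$, where $(Z,L)\sim Q$ and $\bG\sim{\cal N}(0,I_d)$ are independent. The same construction with $P_\rho$ in place of $Q$ gives the model \eqref{model}. Thus $Q_w$ is within distance $\eps'$ of the model. Let $Q_0$ be the law of $(\bG,L)$, which does not depend on $w$.

\begin{lemm}\label{lemm4}
Let $q\ge2$ be an even integer with $N=(d-1)/q\ge8$. For every query $f$, the function $e(w)=\EE_{Q_w}f-\EE_{Q_0}f$ satisfies $(\EE|e(w)|^q)^{1/q}\le CN^{-(m+1)/2}$, where $C$ depends only on $m$ and $B$.
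\end{lemm}
\begin{proof}
Let $f_k(\ell)$ be the symmetric tensor of Hermite coefficients of order $k$ of $f(\cdot,\ell)$. It is characterized by $\langle f_k(\ell),w^{\otimes k}\rangle=\EE[f(\bG,\ell)h_k(w^T\bG)]$ for unit $w$, and its Euclidean norm is at most one. For $0<t<1$ put $f^t(x,\ell)=\EE f(tx+\sqrt{1-t^2}\,\bG,\ell)$, and define $e_t$ like $e$, with $f^t$ in place of $f$. Mehler's formula gives
\[
e_t(w)=\sum_{k\ge2m+2}t^k\langle V_k,w^{\otimes k}\rangle,\qquad V_k=\EE_Q[h_k(Z)f_k(L)].
\]
Indeed, the term $k=0$ cancels, and $V_k=0$ for $1\le k\le2m+1$. Cram\'er's inequality $|h_k(z)|\le2e^{z^2/4}$ shows that $|V_k|\le2e^{B^2/4}$.

With $w'$ an independent copy of $w$,
\[
\EE\langle V_k,w^{\otimes k}\rangle^q=\langle V_k^{\otimes q},\EE w^{\otimes kq}\rangle\le|V_k|^q\big(\EE(w^Tw')^{kq}\big)^{1/2}.
\]
Grouping the factors below into $k$ blocks of length $q/2$, we find
\[
\EE(w^Tw')^{kq}=\prod_{i=1}^{kq/2}\frac{2i-1}{d+2i-2}\le\prod_{r=1}^k\Big(\frac r{N+r}\Big)^{q/2}.
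\]
Minkowski's inequality and $N\ge8$ now give
\[
(\EE|e_t(w)|^q)^{1/q}\le2e^{B^2/4}\Big(\frac{(2m+2)!}{N^{2m+2}}\Big)^{1/4}\sum_{k\ge2m+2}\ \prod_{r=2m+3}^k\Big(\frac r{8+r}\Big)^{1/4}.
\]
The terms of the series are $O(k^{-2})$. This proves the bound for $e_t$, uniformly in $t$.

It remains to let $t\to1$. Under the mixture $\bar Q=\EE_wQ_w$, the conditional law of $x$ given $(Z,L)$ is rotation invariant, and $|x|^2$ has the law of $Z^2+\chi^2_{d-1}$. Hence $\bar Q$ is absolutely continuous with respect to $Q_0$. The functions $f^t$ are bounded and converge to $f$ in $L_2(Q_0)$. Therefore $\EE|e_t(w)-e(w)|\le\EE_{\bar Q}|f^t-f|\to0$, and Fatou's lemma finishes the proof.
\end{proof}

Take $q=2\lceil p^\gamma\rceil$. Then $N^{-(m+1)/2}=O(p^{-(m+1)/2+a/4})$, which is of smaller order than the tolerance $\tau=p^{-(m+1-a)/2}$. By Lemma \ref{lemm4} and Markov's inequality, every fixed query has $\PP[|e(w)|>\tau]\le2^{-q}$ for large $p$.

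Answer a query by $\EE_{Q_0}f$ whenever this is valid for $Q_w$, and by $\EE_{Q_w}f$ otherwise. Fix the internal randomness of the algorithm, and consider the run in which all answers are $\EE_{Q_0}f$. Its queries and its output do not depend on $w$. With probability at least $1-2^{p^\gamma-q}\to1$ over $w$, all these answers are valid, and the actual run coincides with this one.

For a fixed unit vector $u=(u_1,\tilde u)$ we have $u^Tv\le\rho+|\tilde u^Tw|$, and $\PP[|\tilde u^Tw|>a]\le2e^{-da^2/2}$. A union bound over the list shows that the overlap exceeds $\rho+a$ with probability tending to zero, on average over $w$. The same then holds for some fixed $w$.\hfill$\Box$

\subsection{Proof of Corollary \ref{corr1}}

Let $0\le\rho_0<\rho_m(\eps)$. By continuity, $\rho_0<\rho_m(\eps'')$ for some $\eps''>\eps$. Then $\Delta_m(P_\rho)\ge\eps''$ on $[0,\rho_0]$, and Theorem \ref{th1} applies. If $\rho_m(\eps)<\rho_1\le1$, there is a $\rho<\rho_1$ with $\Delta_m(P_\rho)<\eps$. Decreasing $a$ only strengthens the algorithm, so we may assume $a<\rho_1-\rho$. Theorem \ref{th2} then excludes the overlap $\rho_1$.\hfill$\Box$

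\subsection{Proof of Proposition \ref{prop2}}

We use statement 1 of Proposition \ref{prop1} throughout.

For $Y=Z$, write $(Z',(Y,T))$ for the vector in \eqref{Prho}. Then $Z'=(Y-\rho T)/\sqrt{1-\rho^2}$ is standard normal and is a function of $L=(Y,T)$. So $H_g(L)=g\,h(Z')h(Z')^T$ and $\Lambda(g)=\EE[g\,|h(Z')|^2]$. Replacing $g$ by its conditional expectation given $Z'$ proves statement 1.

For $Y=|Z|$, $m=1$ and $\rho=0$, the index given $L$ is uniform on $\{Y,-Y\}$. With $\bar g=\EE[g\mid L]$, the matrix $H_g(L)$ has diagonal $(\bar g,\bar gY^2)$, and it is diagonal when $g$ is even in $z$. Hence $\Lambda(g)\ge\EE[\bar g\max(1,Y^2)]$, with equality for even $g$. Under the constraint $\Lambda(g)\le1$, the mean of $g$ is maximized by keeping the smallest values of $Y$. This is statement 2.

If $k^*>2m$, then $P_0\in{\cal M}_m$ and $\eps_m=0$. Conversely, let $\eps_m=0$. There are functions $g_j\to1$ in $L_1$ with $\Lambda(g_j)\le1$. By \eqref{Lambda} and Fatou's lemma, $H(L)=\EE[h(Z)h(Z)^T\mid L]$ satisfies $\EE\lambda_{\max}(H(L))\le1$. Its first diagonal entry is one, so $\lambda_{\max}(H(L))=1$ almost surely. Since $\EE H(L)=I$, it follows that $H(L)=I$ almost surely. The products $h_ih_j$ with $i,j\le m$ span all polynomials of degree at most $2m$, and therefore $k^*>2m$.\hfill$\Box$

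\end{document}
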